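# Congruence modulo large integers determines a 3-manifold

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that two closed oriented 3-manifolds which are congruent modulo f, in the sense of Lackenby and Gilmer, for infinitely many f are homeomorphic. The same holds for links under Fox's congruence. For hyperbolic manifolds we obtain a uniform bound of sharp order: if two distinct ones are congruent modulo f, the product of their systoles, each truncated at 1, is at most C/f².

## 1. Introduction

All 3-manifolds are oriented, and homeomorphisms preserve orientation. Two closed connected 3-manifolds are *congruent modulo f*, written M ≡_f N, if they have framed link diagrams related by Kirby moves and by changes of framings by multiples of f. Lackenby [La] introduced this relation, following Fox's congruence of knots [Fo]. Gilmer [Gi, Theorem 2.5] showed that it is generated by 1/(fj) surgeries on framed knots, and calls it strong f-congruence. For manifolds containing framed links, the surgeries are performed in the link complement.

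The basic question is whether congruences separate 3-manifolds as they separate integers.

**Previous results.**

- Lackenby [La] and Gilmer [Gi] obtained obstructions from quantum invariants. Gilmer proved that any two of S³, ±Σ(2,3,5) and ±Σ(2,3,7) are congruent for only finitely many f [Gi, Theorem 3.5]. These invariants do not separate all 3-manifolds [Li].
- The Burnside quotient of exponent f of π₁ is a congruence invariant [DP, Gi]. By Coulon–Sela [CS], it separates two closed hyperbolic manifolds with non-isomorphic groups for all large *odd* f, with a threshold depending on the pair. By Xu's profinite rigidity theorem [Xu], it also does so for all sufficiently divisible f. It cannot detect orientation, and for f prime to 30 it does not separate Σ(2,3,5) from S³.
- For knots there are obstructions from Alexander invariants [Fo, NS] and quantum invariants [La], and, for two-strand twists, from the HOMFLY polynomial [ABFR].

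We answer the question in general.

**Theorem A.** *If closed connected 3-manifolds M and N are congruent modulo f for infinitely many f, then they are homeomorphic. The same holds for pairs consisting of such a manifold and an ordered, oriented, framed link.*

**Corollary.** *Suppose that, for infinitely many f, two oriented links in S³ are related by moves that insert f full twists in arbitrarily many parallel strands. Then the links are isotopic. In particular, distinct knots are congruent modulo (f,q) in Fox's sense for only finitely many f.*

To my knowledge the corollary was not known even when one link is the unknot.

Let v(M) be the total volume of the hyperbolic pieces of M, a fixed multiple of its simplicial volume. For closed hyperbolic M put s(M) = min(1, systole of M).

**Theorem B.** *There is an absolute constant C with the following properties.*

1. *If M and N are non-homeomorphic closed hyperbolic manifolds and M ≡_f N, then s(M)s(N) ≤ C/f².*
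2. *If f ≥ C, every hyperbolic manifold congruent modulo f to S³, or to Σ_g×S¹ with g ≥ 2, has a closed geodesic of length at most C/f².*
3. *For every closed connected M and all large f, M minimizes v in its congruence class. If M is hyperbolic, f ≥ C/s(M) suffices.*

Part 2 applies to the mapping torus of any pseudo-Anosov product of f-th powers of Dehn twists, with constants independent of the genus. Dahmani's structure theorem for such subgroups [Da] uses an exponent depending on the surface.

The order f⁻² is optimal: the 1/n surgeries on the figure-eight knot have systole of order n⁻² [NZ], and their congruence classes depend only on n modulo f.

Theorem A is false for Gilmer's coarser relation of f-congruence. If f is prime to p, choose q″ congruent to q modulo f and to q′ modulo p. One type-f surgery on a core then turns L(p,q) into L(p,q″) = L(p,q′).

**Method.** We show that a shortest sequence of surgeries from Y to a fixed M can be chosen to begin either on a canonical torus of Y or on a very short geodesic (Theorem 9). This is an analogue of Greendlinger's lemma, proved by peak reduction.

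The main difficulty is that arbitrarily many surgeries, each with a small geometric effect, can together change the geometry a great deal. We therefore prove the statement for a whole space of cone structures at once. This space is preserved exactly by such surgeries, and it is connected. Connectedness comes from an estimate of Hodgson–Kerckhoff type that does not depend on the number of singular components. The idea of changing cone angles at different rates appears in [HK2, Pu].

We use geometrization throughout.

## 2. Cone deformations

Let X be a compact 3-manifold, possibly disconnected, with toral boundary and a slope s_i on each boundary torus. A *cone structure* with angles α_i ∈ [0,2π] is a finite-volume hyperbolic metric on int X of the following kind. If α_i = 0, the i-th end is a cusp. Otherwise it completes to a closed geodesic of length ℓ_i, cone angle α_i and meridian s_i.

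Each end has a *shape* ζ_i in the Teichmüller space ℍ² of its torus. It is given by the cusp metric, or by the complex length map 𝓛: H₁ → ℂ. Let L(u) be the length of a slope u in this shape, normalized to area one, and let Δ denote geometric intersection number. Then log L(u) is ½-Lipschitz in ζ_i, and

L(u)L(u′) ≥ Δ(u,u′).

Put x_i = α_i² and a_i = α_iℓ_i = x_i/L(s_i)². A simple closed geodesic of length ℓ can be removed and regarded as another end, of angle 2π. Its meridian μ satisfies L(μ)² = 2π/ℓ.

Fix a small absolute constant ε. Call a cone structure *deep* if all a_i < ε and the radius 1 tubes about its singular geodesics are embedded and disjoint. Call a primitive closed geodesic in int X *short* if 2πℓ < ε.

**Lemma 1.** *There is an absolute A > 0 such that, for ε small enough, the following holds in every deep structure. The tubes and cusp neighborhoods of boundary area A about all ends and all short geodesics are embedded and disjoint. The tubes have radius at least 3.*

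*Proof.* In each singular tube of radius 1 the metric is dr² + sinh²r dφ² + cosh²r dz². Replace sinh and cosh by fixed positive functions on (−∞,1] with positive first and second derivatives, unchanged near 1 and exponential near −∞. This gives a complete metric whose curvature is pinched between absolute negative constants. Let ε₀ < 1 be a Margulis constant for such metrics.

Choose A with 2√A < ε₀. A model tube of radius r has boundary area a·sinh r·cosh r. Choose ε < ε₀ so that area A forces r ≥ 3.

A short geodesic misses the singular tubes of radius 2. Otherwise it would lie in a model tube of radius 3, where r is strictly convex, once those tubes are known to embed. So we apply the following argument first to the ends alone, and then to the ends and short geodesics together.

A flat torus of area at most A has an essential loop shorter than ε₀. On a smooth tube of radius at least 3, this loop is not a power of the meridian. Grow the neighborhoods towards area A. At a first contact, a point of the universal cover would be moved less than ε₀ by nontrivial elements of two distinct maximal elementary subgroups. This contradicts the Margulis lemma. ∎

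Nearby cone structures are uniquely parametrized by their angles, including when some angles vanish ([HK1]; [Ko, §2.1]). The shapes vary continuously, and smoothly where all angles are positive. Schläfli's formula reads

(1) V̇ = −¼ Σ ẋ_i / L(s_i)².

**Lemma 2.** *Along a path of deep structures with Lipschitz x_i, the shapes are locally Lipschitz, and almost everywhere*

(2) Σ |ζ̇_i|² ≤ A⁻² Σ (ẋ_i / L(s_i)²)².

*The left side may include the shapes of short geodesics. If the path is defined on [0,t₀), with a_i ≤ ε/2 and with the L(s_i) bounded below, then it extends to t₀.*

*The lemma remains true if s_i switches between two fixed slopes at times when α_i = 0.*

*Proof.* Regard any short geodesics under consideration as ends. First suppose that all angles are positive, and remove the tubes of area A. At each end, write the variation of complex length as

𝓛̇ = −2p𝓛 + 2q Re 𝓛, where p = −ẋ/(4x) and q ∈ ℂ.

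Then |ζ̇| = 2|q|.

The harmonic representative of the deformation has standard part pω_m + qω_l, with the explicit forms of [HK2, §2]. Let r be the tube radius, and put

κ = tanh r, P = p/(sinh r cosh r) = −ẋ/(4A·L(s)²).

In the orthonormal meridian–longitude frame, the tangential entries of the standard part satisfy

ω₂₂ − ω₃₃ = (κ + κ⁻¹)P − (2 + sech²r)q, ω₂₃ = ω₃₂ = −i(P + κq).

Hodgson and Kerckhoff prove the following when all tube radii are at least artanh(1/√3) [HK3, §§2–4]. The total Weitzenböck boundary term is nonnegative, and it is the sum of the boundary terms of the standard parts and a nonpositive correction. The standard term at one end is

A·Im((ω₂₂ − ω₃₃) ω̄₂₃) = A[(κ + κ⁻¹)P² − 2 sech²r · P Re q − κ(2 + sech²r)|q|²].

For r ≥ 3 this is at most A(3P² − |q|²). Hence Σ|q_i|² ≤ 3ΣP_i², which gives (2). Integrating along segments in a small box of parameters x, and using continuity, extends the estimate to vanishing angles.

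For the extension statement we use the limiting argument of [HK2, §3]. By (2), the shapes converge as t → t₀. Also by (2), the logarithm of the length of a short geodesic changes at a bounded rate, so the lengths of closed geodesics stay bounded below. By (1), the volume is bounded. Thus the complements of the area A neighborhoods of the ends have bounded volume and injectivity radius bounded below.

Along a subsequence they converge smoothly, after diffeomorphisms. The finitely many relevant slopes have bounded length, so we may assume that they correspond to fixed slopes in the limit. The limit extends to a deep cone structure. Pull back its local parametrization by one of the diffeomorphisms, far along the sequence. By local uniqueness this family contains the tail of the path, and so extends it. ∎

Fix a sufficiently large absolute constant L₀.

**Lemma 3.** *Let Z be complete hyperbolic of finite volume.*

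*(a) Fill one cusp along a slope of length L ≥ L₀, or drill at most two closed geodesics whose meridians have lengths L ≥ L₀. The result is hyperbolic, and the core of the filling is a short geodesic. Normalized lengths on the tori involved change by a factor of at most 2. The volume changes by at most 4π²/L² per torus.*

*(b) Filling one cusp along any slope, of length L, decreases v by at least 1/(2 max(L,L₀)²).*

*Proof.* (a) Vary the relevant x_i linearly between 0 and 4π². As long as lengths have changed by a factor of at most 2, both a_i and the total change of shape are O(L₀⁻²), by (2). So the factor 2 is never reached, and Lemma 2 continues the path to its end. Apply (1).

(b) Let n be the least positive integer with nL ≥ L₀. The same argument reaches the angle 2π/n, and by (1) the volume drops by at least π²/(4n²L²). This is at least the asserted amount. A k-fold manifold cover of the resulting hyperbolic orbifold maps with degree k to the filled manifold. So v of the filled manifold is at most the volume of the orbifold. ∎

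## 3. A connected space of structures

Fix λ ≥ L₀. Let H be a compact 3-manifold with empty or toral boundary, not assumed hyperbolic. A *λ-structure* on H consists of:

- a link Λ ⊂ int H, whose components z have meridians μ_z;
- for each z, an auxiliary slope σ_z and a number θ_z ∈ [−1,1];
- a deep cone structure on the exterior of Λ, with cusps at ∂H and with angle 2π√|θ_z| at z. The angle is taken about μ_z if θ_z > 0, and about σ_z if θ_z < 0.

We require

(3) min(L(μ_z), L(σ_z)) ≥ λ·exp(1 − θ_z) for every z.

A component with θ_z = 1 is a smooth short geodesic, and may be *deleted* from Λ. A λ-structure with Λ empty is a complete hyperbolic structure on H.

**Proposition 4.** *Every λ-structure can be joined to one with Λ empty by finitely many deletions and paths of λ-structures with Lipschitz θ. In particular H is hyperbolic. If Λ is nonempty, H has a closed geodesic of length at most 2π/λ².*

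*Proof.* Delete all components with θ_z = 1. Let n be the number remaining, and let θ⁰ be the parameter vector. Nearby cone structures are parametrized by θ. Put

F_z(θ) = 1 + log λ − log min(L(μ_z), L(σ_z)),

so that (3) says F_z(θ) ≤ θ_z. By (2), near any λ-structure the map F is Lipschitz in the Euclidean norm with constant at most 8π²/(Aλ²) ≤ ½. This bound does not depend on n.

For t ≥ 0 consider the equations

θ_z = max(θ⁰_z + t, F_z(θ)), z ∈ Λ.

At t = 0 they have the solution θ⁰. The right side is a ½-contraction in θ. So a solution with all θ_z < 1 continues locally to a 2√n-Lipschitz path of solutions. Every solution satisfies (3), and hence a_z ≤ 4π²/λ² ≤ ε/2.

By Lemma 2, the path continues until some θ_z equals 1, which happens by time 2. Delete that component and repeat. The last component deleted is a closed geodesic in the complete structure with L(μ) ≥ λ. ∎

The *tubes* of a λ-structure are the components of Λ and the short geodesics in the complement of Λ. They are disjoint knots in H, and each carries a length function L on its slopes. Deletion does not change the set of tubes.

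**Lemma 5.** *Let b be a tube with meridian μ, and let μ′ be a slope with L(μ), L(μ′) ≥ 8λ. Let H′ be obtained by μ′ surgery on b. Then the same metric defines a λ-structure on H′ with nonempty link. The other tubes and their length functions are unchanged.*

*Proof.* If b is not in Λ, add it with θ_b = 1. If θ_b > 0, set σ_b = μ and change the sign of θ_b. Otherwise keep σ_b and θ_b. Declare μ′ to be the meridian. Condition (3) holds because e² < 8. ∎

## 4. Diagrams

The *class* of a closed, possibly disconnected, 3-manifold is the multiset of its irreducible prime summands other than S³. Thus we discard summands S¹×S², and we identify connected sum with disjoint union.

A *block* is a connected manifold of one of the following kinds:

- a hyperbolic manifold, closed or with toral boundary;
- a closed flat manifold;
- a solid torus;
- a *collar* T²×I;
- a *bundle block*, meaning a circle bundle over a compact surface with nonempty boundary and χ < 0. The surface may be nonorientable.

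A *diagram* is a closed manifold with finitely many disjoint tori, called *edges*, that cut it into blocks. Every irreducible manifold with empty or toral boundary can be cut into blocks.

We assign weights to blocks. Hyperbolic and flat blocks have weight 0, solid tori have weight 1, and collars have weight 4. A bundle block with n boundary tori has weight 2n + 4e, where e ∈ {0,1} is the parity of the Euler characteristic of its capped-off base.

The *complexity* c(D) of a diagram is the pair (total volume of hyperbolic blocks, total weight), ordered lexicographically. Complexities are well-ordered, by the Jørgensen–Thurston theorem [Th].

The *distinguished slope* on a boundary torus is the meridian for a solid torus, and the fibre for a bundle block. If both sides of an edge have distinguished slopes, Δ denotes their intersection number.

A *K-piece* is a bundle block over a pair of pants, together with solid tori attached along two *inner edges*, each with Δ = 2. It is the twisted I-bundle over the Klein bottle. It has a second fibration, as a circle bundle over the Möbius band. The two fibres have intersection number 1, and we call both *fibre slopes* on its outer torus. On any other boundary torus of a bundle block, the only fibre slope is the distinguished one.

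A *defect* is a set of edges of one of the following types.

- **(D1)** An edge between two solid tori with Δ ≤ 1.
- **(D2)** An edge between a solid torus and a bundle block, with Δ = 0, or with Δ = 1 if the bundle block has another boundary torus.
- **(D3)** A *central edge* with bundle blocks on both sides, along which two fibre slopes match, together with the inner edges of each K-piece whose second fibre is used.
- **(D4)** An edge joining a collar to a different block, or joining it to itself with monodromy of |trace| ≤ 2.
- **(D5)** All edges of a flat component consisting of one bundle block with a solid torus on each boundary torus.
- **(D6)** An edge between a solid torus and a hyperbolic block.

Whether a set of edges is a defect depends only on the blocks and on the gluings along those edges. In (D5) all edges have Δ ≤ 6, and the Euler number is zero. A diagram without defects is *reduced*.

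**Lemma 6.** *(a) A defect can be eliminated, giving a diagram of the same class and smaller complexity. Every edge outside the defect survives, and changing its gluing before or after the elimination gives the same class.*

*(b) Every class Y has a reduced diagram D_Y, unique up to homeomorphism.*

*Proof.* (a) We replace the union of the blocks glued along the defect.

For (D1), delete the component.

For (D2) with Δ = 0, the union is a connected sum of n − 1 solid tori and copies of S¹×S². Keep only the solid tori. For Δ = 1, the union is a bundle block with one boundary torus fewer, or a collar, or a bundle over the Möbius band. Subdivide the last as a K-piece. In the two exceptional cases the weight drops from 7 to 4 and from 9 to 8.

For (D3), the union is a circle bundle. If it has boundary, it is a bundle block. If it is closed, split off a fibred solid torus. Merging bundle blocks reduces their total number of boundary tori by two, and parities add. In the closed case, splitting off the solid torus restores only 3 of the 4 units saved. Absorbing a K-piece along its second fibre removes weight 8 and adds at most 4 for parity. Two K-pieces matched along their second fibres give weight 3. So the weight always drops.

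For (D4), absorb the collar into its neighbor. A self-glued collar with |trace| ≤ 2 is flat, or is a circle bundle over a torus or Klein bottle. So it has a diagram of weight at most 3.

For (D5), use a flat block.

For (D6), cut the irreducible summands of the filling into blocks. The volume drops by Lemma 3(b).

(b) Existence follows from (a) and well-ordering. A component of a reduced diagram is one of the following.

- A closed hyperbolic or flat block.
- A lens space other than S³ and S¹×S², with its Heegaard torus.
- An Anosov torus bundle with one fibre.
- A non-flat Seifert manifold, cut around its singular fibres, or around one regular fibre if there are none. Its base is neither a sphere with at most two cone points nor a projective plane with at most one.
- A manifold cut along its JSJ tori and around the singular fibres of its Seifert pieces.

In the last case, attaching the solid tori to their bundle blocks gives Seifert pieces with incompressible boundary, none of them a collar. Only K-pieces have a second fibration. So the absence of (D3) says that the remaining tori form the minimal JSJ family.

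All these components are irreducible and different from S³. Uniqueness now follows from the uniqueness of prime and JSJ decompositions, of the listed Seifert fibrations [Ha, Or], and of Heegaard tori of lens spaces [BO]. ∎

Write c(Y) = c(D_Y), and let H_Y be the disjoint union of the hyperbolic blocks of D_Y. Every non-reduced diagram for Y has complexity greater than c(Y).

## 5. Regluing

Let τ_u be the Dehn twist about a slope u. Let G_f ⊂ SL₂(ℤ) be the normal subgroup generated by all τ_u^f. Its elements are congruent to I modulo f. For f ≥ 3, an element of G_f preserving a slope u is therefore a power of τ_u^f. For γ ∈ G_f, let |γ| be the least number of factors τ_u^{fj} whose product is γ.

A *regluing* cuts a manifold along disjoint tori T and changes the gluings by elements γ_T ∈ G_f. Regluing by τ_u^{fj} is a ±1/(fj) surgery on u. Conversely, each such surgery is a regluing along the boundary of a knot neighborhood. A *regluing of a diagram* is one performed along its edges.

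Twists about the meridian extend over a solid torus. Twists about the fibre on the boundary tori of a bundle block extend over the block exactly when their exponents sum to zero. This follows by twisting along vertical annuli, and from the invariance of the relative Euler number. Consequently a *fibre twist* along a vertical torus or boundary torus of a bundle block can be *transferred* to any boundary torus of that block. If the block is filled to a closed Seifert manifold, a fibre twist of exponent k changes the Euler number by ±k.

For f ≥ 7, develop the Farey complex simplicially onto the tiling of ℍ² by equilateral triangles with angles 2π/f. The rotation group of the tiling is ⟨x,y | x², y³, (xy)^f⟩ = SL₂(ℤ)/±G_f. The fibres of the developing map are the G_f-orbits.

**Lemma 7.** *Let R ≥ 2 and f > 4R. If γ ∈ G_f and the slopes h, m satisfy Δ(h,m) ≤ R and Δ(h,γm) ≤ R, then γ = τ_h^{fi} τ_m^{fj} for some i, j.*

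*Proof.* Take the union of the Farey triangles all of whose vertices u satisfy Δ(h,u) ≤ R, and divide by ⟨τ_h^f⟩. The result is a triangulated disc with the single interior vertex h. Each other vertex meets at most 2R triangles. In the metric of the tiling, all boundary angles are less than π. So the disc develops injectively onto a convex polygon.

The vertices m and γm have the same image, so γm = τ_h^{fi}m for some i. Then τ_h^{−fi}γ preserves m. ∎

In particular, consider an edge between a solid torus and a bundle block. If Δ ≤ 6 before and after a regluing along it, and f > 24, then the regluing is equivalent to a fibre twist.

**Lemma 8.** *Let D and D′ be reduced diagrams.*

*(a) For large f, every regluing of D is reduced.*

*(b) If D′ is homeomorphic to a regluing of D for infinitely many f, then D′ is homeomorphic to D.*

*Proof.* (a) Modulo f, regluing preserves traces, and preserves each Δ up to sign. For large f this excludes (D1), (D2) and (D4), while (D6) cannot be created.

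In a defect of type (D3) or (D5), each edge bounding a solid torus has Δ ≤ 6. For large f it had the same Δ in D, so it was reglued by a fibre twist. Hence the fibre slopes involved are unchanged modulo f. For large f, a match of type (D3) would therefore already be present in D. In case (D5), the Euler number was nonzero in D and has changed by a multiple of f, so it is still nonzero.

(b) Passing to a subsequence, fix the correspondence of blocks and boundary tori. We may assume that D is connected and has an edge.

First suppose that D has no collar. On each boundary torus S of a block, let h_S be the distinguished slope. For hyperbolic blocks choose h_S arbitrarily, subject to the two slopes along each edge being distinct.

Up to finitely many possibilities, a homeomorphism of a block acts on boundary homology by twists about the h_S. The exponents k_S vanish on hyperbolic blocks and sum to zero over each bundle block. Conversely, any exponents satisfying these linear conditions are realized by homeomorphisms.

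Pass to a further subsequence to fix the finite ambiguity, and so identify the blocks of D and D′. Consider an edge, with slopes h and m on its two sides. The two gluings differ by a matrix ψ independent of f, and

ψ = τ_h^{k(f)} γ_f τ_m^{k′(f)}, γ_f ∈ G_f,

where the exponents, taken over all edges, satisfy the linear conditions.

Since Δ(h,γ_f m) = Δ(h,ψm) is constant, Lemma 7 gives ψ = τ_h^k τ_m^{k′} for large f, with k ≡ k(f) and k′ ≡ k′(f) modulo f. As h ≠ m, the integers k and k′ are determined by ψ. They satisfy the linear conditions modulo infinitely many f, hence exactly. So D and D′ are homeomorphic.

Now suppose that D and D′ are Anosov torus bundles. Their monodromies U and U′ are conjugate modulo G_f. The Farey triangles crossed by the axis of U form a strip in which each vertex meets boundedly many triangles. For large f it develops injectively onto a convex strip with all corner angles less than π. That strip is invariant under the image of U. It therefore contains the axis of this isometry in its interior, and is the union of the triangles crossed by that axis. The same holds for U′.

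The conjugacy thus induces an orientation-preserving simplicial isomorphism of the two Farey strips, conjugating U to U′. Such an isomorphism is induced by an element of SL₂(ℤ). So U is conjugate to ±U′, and the congruence of their traces fixes the sign. ∎

## 6. The descent theorem

Fix a class M and numbers λ ≥ L₀ and f satisfying:

- H_M has no closed geodesic of length at most 2π/λ²;
- f ≥ 10⁴λ²;
- every regluing of D_M is reduced.

Call two classes adjacent if they have representatives differing by one 1/(fj) surgery. Let d(Y) be the distance from Y to M in this graph.

A regluing changes d by at most Σ|γ_T|. Call it *efficient* if it decreases d by exactly Σ|γ_T| > 0. The triangle inequality gives two facts, which we use repeatedly.

- Any nontrivial restriction of an efficient regluing to a subfamily of its tori is efficient.
- The composite of two successive efficient regluings along one family of disjoint tori is efficient.

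Consider a λ-structure on H_Y and an efficient regluing along the boundary of one of its tubes. The regluing replaces the meridian μ by a different slope μ′ with f | Δ(μ,μ′). So L(μ)L(μ′) ≥ f. Call the regluing a *descent* if L(μ′) ≤ 8λ. In that case

(4) L(μ) ≥ f/(8λ) ≥ 1250λ.

Put δ = 1/(512λ²). Lemma 3 gives:

(5) *In a complete hyperbolic manifold, drilling at most two geodesics with L(μ) ≥ 300λ adds less than δ to v. Filling a slope of length at most 16λ removes at least δ.*

**Theorem 9.** *If 0 < d(Y) < ∞, then at least one of the following holds.*

*(i) There is an efficient regluing along one edge of D_Y.*

*(ii) Every λ-structure on H_Y has a descent.*

*Proof.* We use induction on d(Y), and assume that (i) fails for Y.

### Step 1. Improving an efficient regluing

*If a λ-structure on H_Y has an efficient regluing along a tube b with L(μ) > 8λ, then it has a descent.*

Among the efficient regluings along b, choose one whose result Y′ has least d. We may assume that L(μ′) > 8λ. Lemma 5 gives a λ-structure with nonempty link on the surgered manifold H′. By Proposition 4, H′ is hyperbolic and has a closed geodesic of length at most 2π/λ². So replacing H_Y by H′ in D_Y gives D_{Y′}, and Y′ ≠ M.

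By induction, Y′ has an efficient regluing along an edge, or a descent along a tube of this structure. By the choice of Y′, the tube is not the new core of b. So the second regluing can be performed first, and it is efficient for Y. Since (i) fails, it is along a tube. The length function of that tube is unchanged, so this is a descent of the original structure.

### Step 2. Changing the structure

*If the complete structure on H_Y has a descent, then so does every λ-structure.*

Along a path from Proposition 4, inequality (2) bounds the rate of change of log L(μ) uniformly over all tubes. By (4), a tube carrying a descent therefore persists, up to isotopy, with L(μ) > 8λ for a uniform time in both directions. By Step 1, all structures in that time interval have descents. So having a descent is constant along the path. It is also unaffected by deletions.

### Step 3. A minimal move

It remains to treat the complete structure. A *move* is an arbitrary diagram D for Y, together with an efficient regluing γ along one edge T. Denote the reglued diagram by D′ and its class by Y′.

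Moves exist: take the first surgery of a shortest path to M, and cut the irreducible summands of the knot exterior into blocks. Choose a move minimizing c(Y′), and subject to that, minimizing c(D). By Lemma 6(a),

(6) *every defect of D, and every defect of D′, contains T.*

Since (i) fails, D is not reduced.

### Step 4. The edge T joins a solid torus to a hyperbolic block

Let Z be that block. Let μ and μ′ be the two filling slopes, measured on the cusp of Z.

Suppose that L(μ) > 16λ. By Lemma 3, filling Z along μ turns D into D_Y, and the core is a tube with L(μ) > 8λ. Step 1 gives the required descent.

Suppose instead that L(μ) ≤ 16λ, so that L(μ′) ≥ 625λ. Filling Z along μ′ turns D′ into D_{Y′}, and the core b is a geodesic whose meridian has length at least 300λ. Hence Y′ ≠ M. By induction, Y′ has an efficient regluing along some a, which is either an edge or a tube carrying a descent of the complete structure.

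In D_{Y′}, split off a solid torus about b, and also about a if a is a tube. By (5), the volume of this diagram is less than v(Y′) + δ. Undoing γ gives a diagram for Y. If a ≠ b, regluing it along a is a move. If a = b, the composite of the two regluings is a move.

In either case, the reglued diagram has a solid torus attached to a hyperbolic block along a slope of length at most 16λ. It lies at b if a is an edge, and at a otherwise. By (5), the result has volume less than v(Y′), contradicting minimality.

From now on T is any other kind of edge, and we derive a contradiction.

### Step 5. The diagram D′ is reduced

Suppose that both D and D′ have defects. By (6), there are four cases.

*Case 1: T joins two solid tori.* Both gluings have Δ ≤ 1. So Y = Y′, contradicting efficiency.

*Case 2: T bounds a collar.* By (6) the collar is glued to itself. The monodromies U and U′ = γU have |trace| ≤ 2, so each fixes a point of the Farey complex.

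We can conjugate U′, without changing it modulo G_f, so that the two fix the same point. Indeed, if their common image in the rotation group is nontrivial, both fixed points lie over its unique fixed point, and we conjugate by G_f. If the image is trivial, both fix vertices, and any conjugation is allowed.

If the common fixed point is not a vertex, then U′U⁻¹ has finite order and is congruent to I modulo f. So U′ = U, contradicting efficiency. If it is a vertex h, then U′ = τ_h^{fj}U. The two components are then circle bundles over a torus or Klein bottle, differing by a fibre twist. This is realized by a move in which the component has weight 3 instead of 4, contradicting minimality.

*Case 3: T has bundle blocks on both sides.* Identify the two sides by the gluing in D. Let h be a fibre slope of both sides. Let k be a fibre slope of the first side such that γk is a fibre slope of the second.

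First suppose that γ is a twist about a slope matched in D. Eliminate the corresponding defect. Then γ becomes a fibre twist in the new bundle block, and can be transferred to one of its edges. This lowers c(D) without changing Y′, a contradiction.

Distinct fibre slopes on one side are distinct modulo f. So if k = h or γk = h, then both hold, and we are in the situation just excluded. Otherwise both sides are K-pieces, and Lemma 7 gives γ = τ_h^{fi}τ_k^{fj}. The excluded situation also covers i = 0 and j = 0. So γ has trace different from 2, and |γ| = 2.

It follows that regluing by τ_h^{fi} is efficient. This regluing matches both pairs of fibre slopes, so it makes the component flat. Its result therefore has complexity at most c(Y′). It is thus another minimal move, and it is of the excluded kind.

*Case 4: T joins a solid torus to a bundle block.* Both gluings have Δ ≤ 6. So we may take γ to be a fibre twist, and Δ is unchanged. Efficiency excludes Δ = 0. The two defects cannot both be of type (D5), since the Euler number changes. So one of them is of type (D2) or (D3).

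For (D2), transfer the twist to another edge of the bundle block. This gives a minimal move violating (6). For (D3), transfer it to the central edge. This gives a minimal move as in Case 3.

Thus D′ is reduced, and c(Y′) = c(D).

### Step 6. Conclusion

Among the reduced diagrams obtained from D by efficient regluings along any number of edges, choose D₁ with least d. Such diagrams exist by Step 5. The class of D₁ is not M, since D is a non-reduced regluing of D₁. Apply the induction hypothesis to D₁.

Suppose that the complete structure of D₁ has a descent. The diagrams D and D₁ have the same hyperbolic blocks. Splitting off the tube in D therefore gives a move for Y. By (4) and (5), its result has volume less than v(Y′), a contradiction.

So D₁ has an efficient regluing along an edge. The result D₂ is an efficient regluing of D, and it is not reduced, by the choice of D₁.

We claim that some efficient regluing of D along a *single* edge is not reduced. Its class would have complexity less than c(D) = c(Y′), which is the final contradiction.

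Let S be the nonempty set of edges reglued in passing from D to D₂. Let Π be a defect of D, and let Π₂ be a defect of D₂.

If some edge of S lies outside some defect of D, reglue along that edge alone. The defect persists, proving the claim. This covers the case S ∩ Π₂ = ∅, since Π₂ is then a defect of D.

So assume that S ⊂ Π and that S meets Π₂. Restrict the regluing to S ∩ Π₂. It remains efficient, and Π₂ remains a defect. Thus we may assume that S ⊂ Π ∩ Π₂, and that S has at least two edges.

Then Π and Π₂ are of type (D3) or (D5). Each edge of S bounding a solid torus has Δ ≤ 6 before and after, so the regluing along it is equivalent to a fibre twist. Transfer all these twists to one edge: the central edge of Π₂ in case (D3), and any edge of Π₂ in case (D5). This does not change the reglued diagram up to homeomorphism, and it does not increase Σ|γ_T|. We obtain the claimed regluing along a single edge. ∎

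## 7. Proofs of the main results

**Theorem A for closed manifolds.** Choose λ ≥ L₀ so that neither H_M nor H_N has a closed geodesic of length at most 2π/λ². By Lemma 8(a), for large f the hypotheses of Section 6 hold, and every regluing of D_N is reduced.

Suppose that M ≡_f N, and choose a regluing D of D_N with least d. If d > 0, apply Theorem 9 to it. Alternative (i) contradicts the choice of D. Alternative (ii) contradicts (4) and the choice of λ, since D has the same hyperbolic blocks as D_N. So D is homeomorphic to D_M.

This holds for infinitely many f, so Lemma 8(b) shows that M and N have the same irreducible summands. The group H₁(·; ℤ/f) is a congruence invariant [Gi], so they also have the same number of summands S¹×S². Hence M and N are homeomorphic.

**Theorem A for links.** Let E and E′ be the link exteriors. Their boundaries are identified by the orders, orientations and framings. Choose exteriors C_i of non-invertible hyperbolic knots, one for each boundary torus, which are pairwise non-homeomorphic and do not occur as hyperbolic pieces of E or E′. Trotter's pretzel knots [Tr] provide infinitely many choices.

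Attach C_i to the i-th boundary torus of both E and E′, by the same map. At most two slopes on this torus bound a disc in E or in E′. Choose the attaching map so that these slopes are very long on C_i. The corresponding fillings of C_i are then hyperbolic, with the core as unique shortest geodesic. We also arrange that these cores are shorter than all closed geodesics in the C_j and in the hyperbolic pieces of E and E′.

The two closed manifolds are congruent for infinitely many f, hence homeomorphic. In their irreducible summands, each C_i is recognized either as a JSJ piece or as the exterior of the shortest geodesic. So the homeomorphisms of summands can be taken to carry each C_i to itself.

A homeomorphism of a non-invertible hyperbolic knot exterior acts trivially on boundary homology. Therefore the irreducible summands of E and E′ are homeomorphic relative to the boundary. The numbers of summands S¹×S² also agree. So E and E′ are homeomorphic relative to the boundary, and the framed pairs are homeomorphic. ∎

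**The corollary.** Inserting f full twists is a ±1/f surgery on an unknot in the link complement. It changes the Seifert framings by multiples of f, and further such surgeries on meridians undo this change. After passing to a subsequence to fix the correspondence of components, Theorem A applies to the zero-framed links. ∎

**Theorem B.** Suppose that M, λ and f satisfy the hypotheses of Section 6. Let N ≡_f M be closed hyperbolic and not in the class M. Since D_N has no edges, Theorem 9 and (4) give a closed geodesic in N of length

(7) ℓ ≤ 128πλ²/f².

For part 1, assume that s(N) ≤ s(M), and put λ² = max(L₀², 4π)/s(M). The diagram D_M has no edges. If f ≥ 10⁴λ², then (7) gives the bound. Otherwise s(M) = O(1/f), and s(M)s(N) ≤ s(M)² gives it.

For part 2, take λ = L₀. The reduced diagram of S³ is empty. That of Σ_g×S¹ consists of a bundle block and one solid torus, with Δ = 1. Each of its regluings has Δ ≡ ±1 modulo f and is not flat, so it is reduced. Thus (7) holds whenever f ≥ 10⁴L₀², whatever the genus.

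For part 3, let f satisfy the hypotheses of Section 6. This holds for all large f by Lemma 8(a), and for f ≥ C/s(M) if M is hyperbolic. Whenever 0 < d(Y) < ∞, Theorem 9 gives a regluing that decreases d. It does not increase v, by Lemma 6(a) in alternative (i), and by (4) and (5) in alternative (ii). Induction on d gives v(Y) ≥ v(M). ∎
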